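\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\sE{\mathscr E}
\def\sD{\mathscr D}
\def\bB{\mathbf B}
\def\bb{\mathbf b}
\def\ul{\underline}
\def\ol{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\title[Hyperbolic-parabolic systems with large data]{Global regularity and the weakly nonlinear limit of hyperbolic-parabolic systems with large data on the torus}
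\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study hyperbolic-parabolic systems with entropy on a flat torus, under the Kawashima condition, when the diffusion has size $\eps$ and the solution has amplitude $\eps R$. Here $R$ is a Reynolds number, and it is allowed to be large. We justify the weakly nonlinear-dissipative approximation for arbitrary smooth data, on its whole lifespan. We then show that the resonant interactions lose at least one space dimension, except for those inside a characteristic hyperplane. This gives global smooth solutions for every $R$, once $\eps$ is small, for all such systems in two dimensions. The same holds in three dimensions if the modes on each characteristic hyperplane do not interact among themselves. Under that condition $R$ may even be a negative power of $\eps$, on every two-dimensional torus and on almost every torus of any dimension. As applications, for a general pressure law and ill-prepared data, the two-dimensional Navier-Stokes-Fourier system is globally regular when the Mach number is below a fixed negative power of the Reynolds number, and three-dimensional compressible magnetohydrodynamics is globally regular for arbitrarily large data at small Mach and Alfv\'en numbers, on every torus.
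\end{abstract}

\maketitle

\section{Introduction}

\subsection{Compressible fluids at low Mach number}
The density $\rho$, velocity $v$, temperature $\theta$ and magnetic field $\bB$ of a viscous, heat conductive and resistive gas satisfy, in nondimensional form,
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\partial_t\rho+\tfrac1\eps\dv(\rho v)=0,\\
&\rho\partial_tv+\tfrac1\eps\big(\rho v\cdot\nabla v+\nabla p-\curl\bB\times\bB\big)=\dv\mathbb S,\\
&\rho e_\theta\partial_t\theta+\tfrac1\eps\big(\rho e_\theta v\cdot\nabla\theta+\theta p_\theta\dv v\big)=\dv(\kappa\nabla\theta)+\mathbb S:\nabla v+\eta|\curl\bB|^2,\\
&\partial_t\bB-\tfrac1\eps\curl(v\times\bB)=-\curl(\eta\curl\bB),\qquad\dv\bB=0.
\end{aligned}\right.
\end{equation}
Here $\mathbb S=\mu(\nabla v+\nabla v^T-\frac2d\dv v\,I)+\mu'\dv v\,I$. The pressure $p$, the internal energy $e$ and the coefficients $\mu,\kappa,\eta>0$, $\mu'\ge0$ are smooth functions of $(\rho,\theta)$. We assume only that $p_\rho>0$, $e_\theta>0$ and $\rho^2e_\rho=p-\theta p_\theta$. For $\bB=0$ this is the Navier-Stokes-Fourier (NSF) system, which we consider in dimension $d\ge2$. With a magnetic field it is the magnetohydrodynamic (MHD) system, and $d=3$. The space variable lies in a flat torus $\T=\R^d/\Lambda$. We write $\Gamma$ for the dual lattice of frequencies.

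We consider solutions at distance $\eps R$ from a constant state $(\rho^\circ,0,\theta^\circ,\bB^\circ)$. Then $v/\eps$ is the physical velocity, $\eps R$ measures the Mach number, and $R$ measures the Reynolds number. The data are ill-prepared, so the solution contains waves of full amplitude and time frequency $1/\eps$. On a torus these waves do not disperse. For small $R$ the diffusion dominates the nonlinearity and the solution is global. This paper is about large $R$.

\subsection{Weakly nonlinear-dissipative approximations}
System \eqref{MHD} is one example of a hyperbolic-parabolic system
\begin{equation}\label{HP}
\partial_tU+\tfrac1\eps\dv F(U)=\dv[D(U)\cdot\nabla U],\qquad U\in\R^n.
\end{equation}
In the time variable $t/\eps$ this is a system of conservation laws with diffusion of size $\eps$. Fix a constant state $U^\circ$ and a smooth change of unknown $U=U(W)$ with $U(0)=U^\circ$. Write the system as
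\begin{equation}\label{Weq}
\partial_tW+\tfrac1\eps X(W)=Y(W),\qquad W=\eps V^\eps,\qquad V^\eps|_{t=0}=V_{in},
\end{equation}
where $X$ comes from the flux and $Y$ from the diffusion. Expand
\[
X(aV)=a\cA V+a^2\cQ(V,V)+O(a^3),\qquad Y(aV)=a\cD V+O(a^2),
\]
with $\cQ$ symmetric and bilinear. For $\tau>0$ put
\[
\cQ_\tau(V,V)=\frac1\tau\int_0^\tau e^{r\cA}\cQ(e^{-r\cA}V,e^{-r\cA}V)\,dr,\qquad
\cD_\tau=\frac1\tau\int_0^\tau e^{r\cA}\cD e^{-r\cA}\,dr,
\]
and let $\cQ_\infty,\cD_\infty$ be the limits as $\tau\to\infty$. The weakly nonlinear-dissipative approximation of Jiang and Levermore \cite{JL} is $V^\eps\approx e^{-t\cA/\eps}\cV$, where
\begin{equation}\label{LS}\tag{LS}
\partial_t\cV+\cQ_\infty(\cV,\cV)=\cD_\infty\cV,\qquad\cV|_{t=0}=V_{in}.
\end{equation}
For the NSF system, \eqref{LS} consists of the incompressible equations and a nonlocal equation for the sound waves.

Three questions arise for a general system. Is the approximation valid for large data and all times? When does \eqref{LS} have global smooth solutions? How large can $R$ be, in terms of $\eps$, for \eqref{HP} itself to have a global smooth solution?

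\subsection{Earlier work}
Global solutions near a constant state go back to Matsumura and Nishida \cite{MN} and, for general systems, to Kawashima \cite{K} and Shizuta and Kawashima \cite{SK}. See \cite{Ad} for recent progress. In the present scaling this theory covers small $R$. Schochet \cite{Sch} developed the filtering method for general hyperbolic systems, and Gallagher \cite{Ga} carried it over to parabolic equations. Jiang and Levermore \cite{JL} derived \eqref{LS}, constructed its global weak solutions, and proved weak-strong uniqueness.

Large data have been treated for particular systems. Hagstrom and Lorenz \cite{HL} obtained global slightly compressible flows close to incompressible ones. For the barotropic Navier-Stokes system on the torus, Masmoudi \cite{Ma} and Danchin \cite{Da} used the explicit structure of the acoustic resonances, and Danchin proved that the compressible solution lives as long as the incompressible one. Fujii \cite{Fu} treated critical data in the whole space, where the waves disperse. Chen, Gui, Hao and Jiang \cite{CGHJ} proved the limit for the NSF system with a general pressure law, for small data on almost every rectangular torus. They pointed to the general system \eqref{HP} as the natural goal, and their paper is our starting point.

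The idea that few resonances imply global regularity is due to Babin, Mahalov and Nicolaenko \cite{BMN}, who used it for rotating fluids. Kishimoto and Yoneda \cite{KY} refined their count, and Cheng and Sakellaris \cite{CS} counted near resonances. See also \cite{LLS} for odd viscosity. Each of these works relies on one explicit dispersion relation. For incompressible MHD, a strong field gives large global solutions in the whole space, where Alfv\'en waves separate \cite{BSS,CCJL}. For compressible MHD near a background field, see the stability result \cite{GHPW} and its references.

\subsection{Entropy structure of the system}
Some systems carry a linear constraint, such as $\dv\bB=0$. We therefore fix real matrices $\Xi_j$, possibly zero, and call a field \emph{admissible} if $\Xi_j\partial_jW=0$. Repeated indices $j,j'$ are summed, and $\Xi(\xi)=\xi_j\Xi_j$. Systems \eqref{HP} and \eqref{Weq} need to agree only on admissible fields. We make three assumptions, for $W$ near $0$.

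\smallskip\noindent\textbf{(H1) Symmetric form.} There is a splitting $W=(W_1,W_2)$ such that
\[
A^0(W)X(W)=A^j(W)\partial_jW,\qquad A^0(W)Y(W)=B^{jj'}(W)\partial_j\partial_{j'}W+G(W)[\nabla W,\nabla W].
\]
All coefficients are smooth. The matrices $A^0$, $A^j$ and $B^{jj'}=B^{j'j}$ are symmetric, and $A^0$ is block diagonal and positive definite. We have $B^{jj'}=\diag(0,B_2^{jj'})$, with $\xi_j\xi_{j'}B_2^{jj'}$ positive definite for $\xi\ne0$. The quadratic term has the form $G=(0,G_2)$.

\smallskip\noindent\textbf{(H2) Conservation and entropy.} Solutions of \eqref{Weq} with admissible data remain admissible. There is a smooth function $E(W)=\frac12W\cdot A^0(0)W+O(|W|^3)$ such that, for every smooth admissible $W$, the fields $X(W)$ and $Y(W)$ are admissible and
\[
\int_\T U'(W)X(W)=\int_\T U'(W)Y(W)=0,\qquad\int_\T E'(W)X(W)=0.
\]

\smallskip\noindent\textbf{(H3) Kawashima condition.} Let $A(\xi)=A^0(0)^{-1}A^j(0)\xi_j$. For $\xi\ne0$, no eigenvector $z$ of $A(\xi)$ satisfies both $z_2=0$ and $\Xi(\xi)z=0$.

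\smallskip
Assumptions (H1) and (H2) are the usual consequences of a strictly convex entropy $H(U)$ \cite{KS,Se}. Indeed, suppose that the equations for $U_1$ have no diffusion and that the diffusive flux of $U_2$ is a symmetric, strongly elliptic tensor applied to $\nabla H_{U_2}$. Take $W=(U_1,H_{U_2})$ minus its value at $U^\circ$, and multiply \eqref{HP} by $U'(W)^TH_{UU}$. This gives (H1), and (H2) holds with $\Xi=0$ and with $E$ the relative entropy.

We equip $\R^n$ with the entropy scalar product defined by $A^0(0)$. After a block diagonal linear change of unknown we may assume that $A^0(0)=I$.

\subsection{The wave operator $\cA$ and its flat modes}
The operator $\cA$ has symbol $iA(k)$, so $e^{r\cA}$ is unitary on every Sobolev space. No assumption is made on the multiplicities of the eigenvalues of $A(\xi)$.

We call $\alpha\in\R^d$ a \emph{flat velocity} if $\alpha\cdot\xi$ is an eigenvalue of $A(\xi)$ for all $\xi$. This means that the characteristic variety contains the hyperplane $\lambda=\alpha\cdot\xi$. The set $\cC$ of flat velocities is finite, and
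\begin{equation}\label{factor}
\det(\lambda-A(\xi))=q(\lambda,\xi)\prod_{\alpha\in\cC}(\lambda-\alpha\cdot\xi)^{m_\alpha},
\end{equation}
where the polynomial $q$ has no factor of the form $\lambda-\alpha\cdot\xi$. Let $P_\alpha(k)$ be the orthogonal projection onto $\ker(A(k)-\alpha\cdot k)$ if this kernel has dimension $m_\alpha$, and let $P_\alpha(k)=0$ otherwise. Let $\cP_\alpha$ be the corresponding Fourier multiplier. We call $\alpha$ \emph{inert} if
\begin{equation}\label{inert}
\cP_\alpha\cQ(\cP_\alpha V,\cP_\alpha V)=0\qquad\text{for every smooth admissible }V.
\end{equation}

Sound waves are not flat. For the NSF system the only flat velocity is $0$, and \eqref{inert} fails because its left side is the nonlinearity of the incompressible equations. For MHD with $\bB^\circ\neq0$ the flat modes are the entropy wave and the Alfv\'en waves, and all of them are inert.

\subsection{Statement of main results}
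Throughout, (H1)--(H3) hold, $s>\frac d2+1$ is an integer, and $V_{in}\in H^s(\T)$ is admissible. We write $\|\cdot\|_\sigma$ for the $H^\sigma$ norm and $\|\cdot\|$ for the $L^2$ norm. Constants and exponents depend only on the system, $U^\circ$, $\T$ and $s$, unless stated otherwise. System \eqref{LS} has a unique maximal solution $\cV\in C([0,T^*);H^s)$.

The first theorem justifies the approximation, in any dimension and on any torus.

\begin{theorem}\label{thmA}
Let $I=[0,T]$ with $T<T^*$, or $I=[0,\infty)$ if $T^*=\infty$. Assume that $\sup_I\|\cV\|_s\le K<\infty$. Then for $\eps\le\eps_0(K,I)$ the solution $V^\eps$ of \eqref{Weq} exists on $I$, satisfies $\|V^\eps\|_s\le C(1+K)^{2s}$, and
\[
\sup_{t\in I}\|V^\eps(t)-e^{-t\cA/\eps}\cV(t)\|_{s-1}\longrightarrow0\qquad\text{as }\eps\to0.
\]
The convergence is uniform over all data with the same $K$ and $I$.
\end{theorem}

The next two theorems involve a set $\mathfrak L$ of lattices, defined in Section \ref{sec:thin}. It depends only on $A(\xi)$, and it contains $g\Z^d$ for almost every matrix $g$.

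\begin{theorem}\label{thmB}
If $d\le2$, then $T^*=\infty$ and $\cV$ is bounded in $H^s$. If $d=3$, or if $d$ is arbitrary and $\Gamma\in\mathfrak L$, the same holds provided that
\[
\int_0^{T^*}\|\cP_\alpha\cV\|_{L^\infty}^2\,dt<\infty\qquad\text{for every $\alpha\in\cC$ that is not inert.}
\]
\end{theorem}

Our main result is the following global existence theorem for the original system.

\begin{theorem}\label{thmC}
Put $R=2+\|V_{in}\|_s$ and $R_0=1+\|V_{in}\|$. There is $\gamma\ge1$ such that \eqref{Weq} has a unique global solution in each of the following cases.
\begin{itemize}
\item[(i)] $\eps\le R^{-\gamma}$, and either $d=1$, or all flat velocities are inert and $d=2$, or all flat velocities are inert and $\Gamma\in\mathfrak L$.
\item[(ii)] $\eps\le R^{-\gamma}e^{-\gamma R_0^4}$, and either $d=2$, or all flat velocities are inert and $d=3$.
\end{itemize}
The norm $\|V^\eps(t)\|_s$ is bounded by $R^\gamma$ in case (i) and by $R^\gamma e^{\gamma R_0^4}$ in case (ii). The solution converges exponentially to a constant as $t\to\infty$.
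\end{theorem}

In all these cases Theorems \ref{thmA} and \ref{thmB} also give convergence to the approximation, uniformly on $[0,\infty)$. For diffusion of size $\eps$, the small data theory allows amplitude $c\eps$. Case (i) allows amplitude of order $\eps^{1-1/\gamma}$, and case (ii) allows amplitude of order $\eps|\log\eps|^{1/4}$.

We apply these results to \eqref{MHD}, with $W=(\rho-\rho^\circ,v,\theta-\theta^\circ,\bB-\bB^\circ)$.

\begin{corollary}\label{corNSF}
Consider the NSF system on any torus.
\begin{itemize}
\item[(a)] If $d=2$, there is $\gamma$ such that the solution is global whenever $\eps\le R^{-\gamma}$. The convergence in Theorem \ref{thmA} holds on $[0,\infty)$ for all data.
\item[(b)] If $d=3$, let $u^I$ solve the incompressible Navier-Stokes equations with viscosity $\mu^\circ/\rho^\circ$, starting from the solenoidal part of the velocity in $V_{in}$. The conclusions of Theorem \ref{thmA} hold on $[0,T]$ if $u^I\in C([0,T];H^s)$, and on $[0,\infty)$ if $u^I\in C([0,\infty);H^s)$.
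\end{itemize}
\end{corollary}

\begin{corollary}\label{corMHD}
Consider the MHD system on any three-dimensional torus, with any $\bB^\circ\neq0$. For all admissible $V_{in}\in H^s$, $s\ge3$, the solution is global whenever $\eps\le R^{-\gamma}e^{-\gamma R_0^4}$, and the convergence in Theorem \ref{thmA} holds on $[0,\infty)$. On almost every torus the condition $\eps\le R^{-\gamma}$ suffices.
\end{corollary}

\begin{remark}
Some condition on the flat modes is to be expected when $d=3$. Without it, Theorem \ref{thmB} would assert the global regularity of the unforced incompressible Navier-Stokes equations. We do not optimize $\gamma$. Unlike \cite{CGHJ}, we do not work in critical spaces, and we claim no convergence rate in Theorem \ref{thmA}.
\end{remark}

\subsection{Novelties of this paper}
The first point is a description of the resonances that needs no formula for the eigenvalues. The product of all resonance functions, except those inside one characteristic hyperplane, is a polynomial. It is not zero, because the equation $\lambda(\xi)+\lambda'(\xi')=\lambda''(\xi+\xi')$ has only linear solutions.

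The second point is that the lattice points where a nonzero polynomial is smaller than a fixed constant form a set of codimension one, in the sense needed for a convolution estimate. This extends the restricted convolution lemma of \cite{BMN} to every system, and to near resonances.

The third point is that Theorem \ref{thmC} is not proved by comparison with \eqref{LS}. Such a comparison requires a stability estimate, with exponentially large constants, and control of small divisors. We average over a finite window instead, and estimate the resulting system directly. This gives explicit thresholds on every torus, and polynomial ones in case (i).

\section{Analytic toolbox}\label{sec:tools}

Integrals over $\T$ are normalized. We write $\bar f$ for the mean of $f$, $\ul f=f-\bar f$, and $S_M$ for the projection onto frequencies $|k|\le M$. Let $f_1=S_1f$ and $f_N=(S_N-S_{N/2})f$ for $N=2,4,8,\dots$, and put
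\[
[f]_r=\sum_NN^{r/2}\|f_N\|.
\]
Splitting this sum at the optimal $N$ gives
\begin{equation}\label{interp}
[f]_1\lesssim\|f\|^{1/2}\|f\|_1^{1/2},\qquad[f]_1\le[f]_2\lesssim|\bar f|+\|\ul f\|^{1/2}\|\nabla^2f\|^{1/2}.
\end{equation}
We use the standard product, composition and commutator estimates \cite{Maj}. In particular $H^{s-1}$ is an algebra contained in $L^\infty$, and
\begin{gather}
\|[\partial^\beta,f]g\|\lesssim\|\nabla f\|_{L^\infty}\|g\|_{s-1}+\|\nabla f\|_{s-1}\|g\|_{L^\infty}\qquad(|\beta|\le s),\label{comm}\\
\|\cQ(V,V)\|_{\sigma-1}\lesssim\|V\|_{L^\infty}\|\nabla V\|_{\sigma-1}\qquad(\sigma=1,\dots,s),\label{tame}\\
\|\cQ(V,V')\|_{\sigma-1}+\|\cQ_\tau(V,V')\|_{\sigma-1}\lesssim\|V\|_\sigma\|V'\|_\sigma\qquad(\sigma=s-1,\ s).\label{bil}
\end{gather}
The bound for $\cQ_\tau$ follows from that for $\cQ$ by unitarity. On trigonometric polynomials the averages converge as $\tau\to\infty$, and the limit keeps the resonant terms. So $\cQ_\infty$ and $\cD_\infty$ are well defined, \eqref{bil} holds for $\tau=\infty$, and both operators commute with the action of $e^{r\cA}$.

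The following is the compensating function of \cite{SK}, with the constraint included.

\begin{lemma}\label{lem:J}
There is a bounded family of Hermitian matrices $J(\omega)$, $|\omega|=1$, such that
\[
\langle i[A(\omega),J(\omega)]z,z\rangle\le|z_2|^2-c|z|^2\qquad\text{whenever }\Xi(\omega)z=0.
\]
\end{lemma}

\begin{proof}
Let $\Theta(\omega)$ be the symmetric matrix of the form $|z_2|^2+|\Xi(\omega)z|^2$. Fix $\omega$ and let $\Pi_\lambda$ be the eigenprojections of $A(\omega)$. The matrix $J=\sum_{\lambda\ne\lambda'}\Pi_\lambda\Theta\Pi_{\lambda'}/(i\lambda-i\lambda')$ is Hermitian, and
\[
\Theta-i[A,J]=\sum_\lambda\Pi_\lambda\Theta\Pi_\lambda.
\]
The right side is positive definite by (H3). With the same $J$, the left side stays uniformly positive definite near $\omega$. Finitely many such neighborhoods cover the sphere.
\end{proof}

Expanding (H2) in powers of the amplitude shows that $\cA V$, $\cD V$ and $\cQ(V,V)$ are admissible if $V$ is. Hence $A(k)$ preserves $\ker\Xi(k)$, and $e^{r\cA}$, $\cP_\alpha$, $\cD_\tau$, $\cQ_\tau$ all preserve admissibility. The next lemma is a version for finite $\tau$ of identities in \cite{JL}.

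\begin{lemma}\label{lem:avg}
There is $\tau_0$ such that, for $\tau_0\le\tau\le\infty$ and admissible $V\in H^s$,
\begin{gather}
\langle\widehat{(\cD_\tau V)}_k,\widehat V_k\rangle\le-c|k|^2|\widehat V_k|^2\qquad(k\in\Gamma),\label{coer}\\
|\langle\cQ_\tau(V,V),V\rangle|\lesssim\tau^{-1}\|V\|_s^3,\qquad\big|\ol{\cQ_\tau(V,V)}\big|\lesssim\tau^{-1}\|V\|^2.\label{cancel}
\end{gather}
\end{lemma}

\begin{proof}
Let $k\neq0$ and $z(r)=e^{-irA(k)}\widehat V_k$. Lemma \ref{lem:J} gives $\frac d{dr}\langle Jz,z\rangle\le|k|(|z_2|^2-c|z|^2)$. Therefore
\[
\frac1\tau\int_0^\tau|z_2(r)|^2dr\ge\Big(c-\frac C{\tau|k|}\Big)|\widehat V_k|^2.
\]
Since $|k|$ is bounded below on $\Gamma\setminus\{0\}$, the ellipticity in (H1) gives \eqref{coer}.

For \eqref{cancel} we may assume that $V$ is smooth. Let $E_3$ be the cubic Taylor term of $E$, and $U_2$ the quadratic Taylor term of $U(W)$. The cubic part of $\int E'X=0$ and the quadratic part of $\int U'X=0$, applied to $V_r=e^{-r\cA}V$, read
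\[
\langle\cQ(V_r,V_r),V_r\rangle=\frac d{dr}\int E_3(V_r),\qquad U'(0)\,\ol{\cQ(V_r,V_r)}=\frac d{dr}\int U_2(V_r).
\]
Average over $0\le r\le\tau$. The group is unitary and preserves means, so \eqref{cancel} follows.
\end{proof}

We use the following local existence theorem \cite{K,Se}. It is stated there on $\R^d$, and the proof is the same on $\T$. Under (H1), for fixed $\eps$ and data in $H^s$ with values in a small ball around $0$, system \eqref{Weq} has a unique solution with $W\in C([0,T];H^s)$ and $W_2\in L^2(0,T;H^{s+1})$. The time $T$ depends on the data only through a bound for their $H^s$ norm. Energy estimates for this solution are justified by mollification in the usual way.

By \eqref{bil} and \eqref{coer}, system \eqref{LS} is semilinear parabolic on admissible fields. The contraction principle gives a unique maximal solution in $C([0,T^*);H^s)\cap L^2_{loc}([0,T^*);H^{s+1})$, and $\|\cV\|_s$ is unbounded if $T^*<\infty$. By Lemma \ref{lem:avg},
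\begin{equation}\label{LSenergy}
\ol{\cV}(t)=\ol V_{in},\qquad\frac d{dt}\|\ul\cV\|^2+c\|\nabla\cV\|^2\le0.
\end{equation}

\section{Proof of the main theorems}\label{sec:main}

We drop the superscript from $V^\eps$ and set
\[
s_0=\max\{1,\tfrac{d-1}2\}.
\]
Thus $s_0\le s-1$ and $\frac d2+1-s_0\le\frac32$. The proof has five steps. The four propositions stated here are proved in Sections \ref{sec:apriori}--\ref{sec:limit}.

\subsection*{First step. Uniform estimates}
A bound in $H^{s_0}$ controls the $H^s$ norm, with only a polynomial loss.

\begin{proposition}\label{prop:unif}
There are $c_0>0$ and $C_0\ge4$ with the following property. Let $L\ge1$ and $\eps L^2\le c_0$, and let $V$ solve \eqref{Weq} on $[0,T]$ with $\|V\|_s\le L$.
\begin{itemize}
\item[(a)] Suppose $K\ge1$, $L\ge C_0K^{2s}$, $\|V_{in}\|_s\le K$, and $\|V\|_{s_0}\le K$ on $[0,T]$. Then $\|V\|_s\le L/2$ on $[0,T]$.
\item[(b)] $\|\ul V(T)\|_s^2\lesssim L^2e^{-T}+L^{s+1}\int_0^Te^{t-T}\|\ul V(t)\|^2dt$.
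\item[(c)] $|\ol V(t)-\ol V_{in}|\lesssim\eps L^2$ on $[0,T]$.
\item[(d)] Suppose $\|V_{in}\|_s\le L/4$ and $\|\ul V(T)\|_s\le c_0$. Then $V$ is global, $\|V\|_s\le L$, and $\|\ul V(t)\|_s\lesssim e^{-c(t-T)}\|\ul V(T)\|_s$ for $t\ge T$.
\end{itemize}
\end{proposition}

\subsection*{Second step. Reduction to an averaged system}
Let $\cH_M$ be the space of real admissible trigonometric polynomials with frequencies $|k|\le M$.

\begin{proposition}\label{prop:red}
There are $C_1\geq2$ and $\gamma_1$ with the following property. Let
\begin{equation}\label{param}
L\ge1,\qquad0<\delta\le1,\qquad M=C_1L^2/\delta,\qquad1\le\tau<\infty,\qquad\eps\le\tau^{-1}M^{-\gamma_1}.
\end{equation}
Then $\eps L^2\le c_0$. If $V$ solves \eqref{Weq} on $[0,T]$ with $\|V\|_s\le L$, there is $Z\in C^1([0,T];\cH_M)$ such that $\|Z\|_s\le2L$, $\|Z-V\|_{s-1}\le\delta$, and
\begin{equation}\label{Zeq}
\partial_tZ+\tfrac1\eps\cA Z+S_M\cQ_\tau(Z,Z)=\cD_\tau Z+f,\qquad\|f\|_{s-2}\le\delta.
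\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $L=C_0(1+K)^{2s}$, and first let $I=[0,T]$. Given $\delta$, define $M$ by \eqref{param}. Since $\cH_M$ has finite dimension, we can choose $\tau$ such that
\[
\|(\cQ_\tau-\cQ_\infty)(Z,Z)\|_{s-2}+\|(\cD_\tau-\cD_\infty)Z\|_{s-2}\le\delta\qquad(Z\in\cH_M,\ \|Z\|_s\le2L).
\]
Let $\eps$ satisfy \eqref{param}. Consider any interval $[0,T']\subset I$ on which $V$ exists and $\|V\|_s\le L$, and take $Z$ from Proposition \ref{prop:red}. By \eqref{bil}, $\|(1-S_M)\cQ_\infty(Z,Z)\|_{s-2}\lesssim L^2/M\le\delta$. Hence $e^{t\cA/\eps}Z$ solves the equation in \eqref{LS} up to an error $O(\delta)$ in $H^{s-2}$. By \eqref{bil} and \eqref{coer}, the difference $\Psi=e^{t\cA/\eps}Z-\cV$ satisfies
\[
\frac d{dt}\|\Psi\|_{s-1}^2+c\|\nabla\Psi\|_{s-1}^2\lesssim(L\|\Psi\|_{s-1}+\delta)\|\Psi\|_s,\qquad\|\Psi(0)\|_{s-1}\le\delta.
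\]
Young's and Gronwall's inequalities give
\begin{equation}\label{close}
\|V-e^{-t\cA/\eps}\cV\|_{s-1}\lesssim\delta e^{CL^2T}\qquad\text{on }[0,T'].
\end{equation}
For small $\delta$ this implies $\|V\|_{s_0}\le1+K$, so $\|V\|_s\le L/2$ by Proposition \ref{prop:unif}(a). By continuity we may take $T'=T$. As $\delta$ is arbitrary, the theorem follows for finite $T$.

Now let $I=[0,\infty)$ and $0<\zeta\le c_0$. By \eqref{LSenergy} and interpolation, $\|\ul\cV(t)\|_{s-1}\lesssim Ke^{-ct}$. Apply the finite time result, choosing first $T$ large and then $\delta$ small. By \eqref{close} and Proposition \ref{prop:unif}(b), we can arrange that $\|\ul V(T)\|_s\le\zeta$, that $\|\ul\cV(t)\|_{s-1}\le\zeta$ for $t\ge T$, and that the right side of \eqref{close} is at most $\zeta$. By parts (c) and (d) of that proposition, $V$ is global and
\[
\|V-e^{-t\cA/\eps}\cV\|_{s-1}\lesssim\zeta+\eps L^2\qquad(t\ge T).
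\]
All choices depend on the data only through $K$.
\end{proof}

\subsection*{Third step. Structure of the resonances}
Define the flat part of the nonlinearity by
\[
\cQ_\flat(Z)=\sum_{\alpha\in\cC}\cP_\alpha\cQ(\cP_\alpha Z,\cP_\alpha Z).
\]
What remains obeys the product estimates of a lower dimension $r$.

\begin{proposition}\label{prop:res}
Let $M\geq1$, $1\le\tau\le\infty$, $1\le\sigma\le s$ and $Z\in\cH_M$. Then
\[
\cQ_\tau(Z,Z)=\cQ_\flat(Z)+\mathcal R_\tau(Z)+\mathcal N_\tau(Z),
\]
\[
\|\mathcal R_\tau(Z)\|_{\sigma-1}\lesssim[Z]_r\|\nabla Z\|_{\sigma-1},\qquad\|\mathcal N_\tau(Z)\|_{s-1}\lesssim\tau^{-1}M^C\|Z\|^2,
\]
in each of the following versions:
\begin{itemize}
\item[(A)] on every torus, with $r=d$ and with $\cQ_\flat$ replaced by $0$;
\item[(B)] on every torus, with $r=d-1$;
\item[(C)] for $\Gamma\in\mathfrak L$, with $r=1$.
\end{itemize}
For $\tau=\infty$ we have $\mathcal N_\infty=0$, and the statement holds for all admissible $Z\in H^s$.
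\end{proposition}

\subsection*{Fourth step. Bounds for the reduced system}
The constants in the next proposition do not depend on $L$.

\begin{proposition}\label{prop:Z}
There is $\gamma_2$ with the following property. Let $V$ and $Z$ be as in Proposition \ref{prop:red}, with $\tau\ge M^{\gamma_2}$ and $T\le1/\delta$. Then on $[0,T]$
\begin{equation}\label{ZL2}
\|\ul Z(t)\|^2\lesssim R_0^2e^{-ct}+\delta^2.
\end{equation}
Moreover, $\|Z\|_{s_0}\le R^C$ for the systems and tori in case (i) of Theorem \ref{thmC}, and $\|Z\|_{s_0}\le Re^{CR_0^4}$ for those in case (ii).
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $K-1\ge R$ be the bound for $\|Z\|_{s_0}$ in Proposition \ref{prop:Z}. With a large constant $L_0$, choose
\[
L=\max\{C_0K^{2s},L_0\},\qquad\delta=L^{-s-1},\qquad M=C_1L^2/\delta,\qquad\tau=M^{\gamma_2}.
\]
Condition \eqref{param} holds if $\eps\le K^{-C}$. This follows from the hypothesis of the theorem once $\gamma$ is large.

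Let $[0,T']\subset[0,L]$ be an interval on which $V$ exists and $\|V\|_s\le L$. Propositions \ref{prop:red} and \ref{prop:Z} give $\|V\|_{s_0}\le K$ there. Proposition \ref{prop:unif}(a) then gives $\|V\|_s\le L/2$. By continuity, $V$ exists on $[0,L]$ with this bound. By \eqref{ZL2} and Proposition \ref{prop:unif}(b),
\[
\|\ul V(L)\|_s^2\lesssim L^{s+3}e^{-cL}+L^{s+1}\delta^2.
\]
So $\|\ul V(L)\|_s\le c_0$ if $L_0$ is large. Proposition \ref{prop:unif}(d) gives global existence, the bound $\|V\|_s\le L\le K^C$, and exponential decay of $\ul V$. Since the mean of $U(\eps V)$ is conserved, $V$ converges exponentially to a constant.
\end{proof}

\subsection*{Fifth step. The limit system and the applications}
Theorem \ref{thmB} follows from the estimates of the fourth step with $\tau=\infty$ and $\delta=0$, as shown in Section \ref{sec:limit}. The corollaries are proved in Section \ref{sec:fluids}.

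\section{A priori estimates for the scaled system}\label{sec:apriori}

We prove Proposition \ref{prop:unif}. A tilde denotes multiplication on the left by $(A^0)^{-1}$. The equation for $V$ is
\begin{equation}\label{Veq}
\partial_tV+\tfrac1\eps\tilde A^j(\eps V)\partial_jV=\tilde B^{jj'}(\eps V)\partial_j\partial_{j'}V+\eps\tilde G(\eps V)[\nabla V,\nabla V].
\end{equation}
Its right side has zero first block, and only $V_2$ is differentiated twice. Put $\chi_k=\min\{|k|,\eps^{-1/2}\}$ and
\[
\sD=\|\nabla V_2\|_s^2+\sum_k\chi_k^2\langle k\rangle^{2s}|\widehat V_k|^2\ \gtrsim\ \|\ul V\|_s^2.
\]

\begin{lemma}\label{lem:energy}
If $\|V\|_s\le L$ and $\eps L^2$ is small enough, there is a functional $\sE\approx\|\ul V\|_s^2$ such that
\begin{equation}\label{Lyap}
\sE'+c\sD\le C\|\nabla V\|_{L^\infty}\sE.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sE_0=\sum_{1\le|\beta|\le s}\int A^0(\eps V)V^\beta\cdot V^\beta$, where $V^\beta=\partial^\beta V$. By \eqref{Veq} and the symmetry of $A^j$, the time derivative of each term is
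\begin{align*}
&\int\big(\partial_tA^0+\tfrac1\eps\partial_jA^j\big)V^\beta\cdot V^\beta-\frac2\eps\int A^0[\partial^\beta,\tilde A^j]\partial_jV\cdot V^\beta+2\int B^{jj'}\partial_j\partial_{j'}V^\beta\cdot V^\beta\\
&\qquad+2\int A^0\Big([\partial^\beta,\tilde B^{jj'}]\partial_j\partial_{j'}V+\eps\,\partial^\beta\big(\tilde G[\nabla V,\nabla V]\big)\Big)\cdot V^\beta.
\end{align*}
All coefficients are evaluated at $\eps V$, so each derivative of a coefficient produces a factor $\eps$.

From \eqref{Veq}, $\|\eps\partial_tV\|_{L^\infty}\lesssim\|\nabla V\|_{L^\infty}+\eps\|\nabla V_2\|_s$. With \eqref{comm}, this bounds the first two terms by $C\|\nabla V\|_{L^\infty}\|\ul V\|_s^2+C\eps L\sD$. In the third term we integrate by parts and replace $B^{jj'}(\eps V)$ by $B^{jj'}(0)$. By (H1) and Plancherel's theorem, this term is at most $-c\|\nabla V_2^\beta\|^2+C\eps L\sD$. In the last term, the commutator has $L^2$ norm $O(\eps L\|\nabla V_2\|_s)$. The part containing $\tilde G$ is paired only with $V_2^\beta$, so one integration by parts bounds it by $C\eps L\|\ul V\|_s\|\nabla V_2\|_s$. Summing over $\beta$ and using Poincar\'e's inequality,
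\begin{equation}\label{E0}
\sE_0'+c\|\nabla V_2\|_s^2\le C\|\nabla V\|_{L^\infty}\|\ul V\|_s^2+C\eps L\sD.
\end{equation}

Next let
\[
\sE_1=\eps\sum_{k\ne0}|k|^{-1}\chi_k^2\langle k\rangle^{2s}\big\langle J(k/|k|)\widehat V_k,\widehat V_k\big\rangle,\qquad\text{so that}\quad|\sE_1|\lesssim\eps^{1/2}\|\ul V\|_s^2.
\]
By \eqref{Veq}, the field $h=\partial_tV+\eps^{-1}\cA V$ satisfies $\|h\|_{s-1}\lesssim L\|\ul V\|_s+\|\nabla V_2\|_s\lesssim L\sD^{1/2}$. Lemma \ref{lem:J} and the bound $\eps\chi_k\le\eps^{1/2}$ give
\[
\sE_1'\le\|\nabla V_2\|_s^2-c\sum_k\chi_k^2\langle k\rangle^{2s}|\widehat V_k|^2+C\eps^{1/2}L\sD.
\]
Add a small fixed multiple of this to \eqref{E0}. The terms $\eps L\sD$ and $\eps^{1/2}L\sD$ are absorbed when $\eps L^2$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unif}]
For $1\le N\le\eps^{-1/2}$ and $0\le\sigma\le s$, separating the frequencies at $N$ gives
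\begin{equation}\label{split}
\sD\ge N^2\big(\|\ul V\|_s^2-CN^{2(s-\sigma)}\|\ul V\|_\sigma^2\big).
\end{equation}

(a) Let $N=C''K^2$ and $\sE_*=C'K^2N^{2(s-s_0)}$, with constants $C',C''\geq1$ to be chosen. If $C_0\ge C''$, then $N\le L\le\eps^{-1/2}$. Choose $C'$ so that $\sE(0)\le\sE_*$ and so that, by \eqref{split}, $\sE\ge\sE_*$ implies $\sD\gtrsim N^2\sE$. When $\sE_*\le\sE\le2\sE_*$, the Cauchy--Schwarz inequality on the Fourier side gives
\[
\|\nabla V\|_{L^\infty}\lesssim N^{\frac d2+1-s_0}K+N^{\frac d2+1-s}\sE^{1/2}\lesssim N^{3/2}K.
\]
Then \eqref{Lyap} gives $\sE'\le(-cN^2+CN^{3/2}K)\sE$, which is negative if $C''$ is large. Hence $\sE\le\sE_*$ on $[0,T]$. So $\|V\|_s\lesssim K^{2s}$, and (a) follows for large $C_0$.

(b) We have $\|\nabla V\|_{L^\infty}\lesssim L$. Use \eqref{split} with $\sigma=0$ and with $N^2$ a large constant multiple of $L$, which is allowed for small $c_0$. Then \eqref{Lyap} gives $\sE'+\sE\lesssim L^{s+1}\|\ul V\|^2$.

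(c) By (H2) the mean of $U(\eps V)=U^\circ+\eps U'(0)V+O(\eps^2|V|^2)$ is constant, and $U'(0)$ is invertible.

(d) Since $\|\nabla V\|_{L^\infty}\lesssim\sE^{1/2}$, inequality \eqref{Lyap} gives $\sE'+c\sE\le0$ as long as $\sE$ is small and $\|V\|_s\le L$. Together with (c), this gives $\|V\|_s\le L/4+Cc_0\le L/2$ for $t\ge T$, if $c_0$ is small. A continuity argument completes the proof.
\end{proof}

\section{Averaging over a finite window}\label{sec:avg}

We prove Proposition \ref{prop:red} by a change of unknown of the kind used in \cite{Sch}. We combine it with local averaging, a classical device for ordinary differential equations \cite{SVM}, so that no small divisor appears.

On $\cH_M$ define the vector fields
\[
\cF(V)=\cD V-S_M\cQ(V,V),\qquad\cF^r(V)=e^{r\cA}\cF(e^{-r\cA}V),\qquad\cF_\tau=\frac1\tau\int_0^\tau\cF^r\,dr.
\]
Thus $\cF_\tau(V)=\cD_\tau V-S_M\cQ_\tau(V,V)$. The norms $\|\cdot\|_\sigma$, $0\le\sigma\le s$, are equivalent on $\cH_M$ up to a factor $CM^s$, and $2L\le M$. So on the ball $\|V\|_s\le2L$, the map $\cF^r$ and its derivative are bounded by $M^C$ in all these norms, uniformly in $r$.

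Let $V_M=S_MV$. By Taylor's formula in \eqref{Veq},
\[
\partial_tV+\eps^{-1}\cA V=\cD V-\cQ(V,V)+O(\eps L^3)\qquad\text{in }L^2.
\]
By \eqref{bil}, $\|\cQ(V,V)-\cQ(V_M,V_M)\|_{s-2}\lesssim L\|V-V_M\|_{s-1}\le L^2/M$. Hence
\begin{equation}\label{VM}
\partial_tV_M+\tfrac1\eps\cA V_M=\cF(V_M)+g,\qquad\|g\|_{s-2}\le CL^2/M+\eps M^C.
\end{equation}
Here $g$ takes values in $\cH_M$, because all the other terms do. Define
\[
\cK(V)=\int_0^\tau\Big(1-\frac r\tau\Big)\cF^r(V)\,dr,\qquad Z=V_M+\eps\cK(V_M).
\]
The map $\cK$ and its derivative $\cK'$ are bounded by $\tau M^C$ on the same ball. Since $\partial_r\cF^r(V)=\cA\cF^r(V)-(\cF^r)'(V)\cA V$, an integration by parts gives
\[
\cA\cK(V)-\cK'(V)\cA V=\cF_\tau(V)-\cF(V).
\]
Combining this with \eqref{VM},
\[
\partial_tZ+\tfrac1\eps\cA Z=\cF_\tau(V_M)+g+\eps\cK'(V_M)\big(\cF(V_M)+g\big).
\]
Now $\|Z-V_M\|_s\le\eps\tau M^C\le L$ if $\gamma_1$ is large. So we may replace $\cF_\tau(V_M)$ by $\cF_\tau(Z)$ at the cost of an error $\eps\tau M^C$. This gives the equation in \eqref{Zeq}, with
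\[
\|f\|_{s-2}+\|Z-V\|_{s-1}\le CL^2/M+\eps\tau M^C.
\]
The first term is at most $\delta/2$ if $C_1$ is large. The second is at most $1/M\le\delta/2$ if $\gamma_1$ is large. Finally, $\eps L^2\le M^{1-\gamma_1}\le c_0$ for large $\gamma_1$. \qed

\section{Small divisors and thin sets}\label{sec:thin}

This section proves Proposition \ref{prop:res}.

\subsection{The resonance polynomial}
Following \eqref{factor}, we list the eigenvalues $\lambda_1(\xi),\dots,\lambda_n(\xi)$ of $A(\xi)$ as follows. Each $\alpha\in\cC$ has a set $I_\alpha$ of $m_\alpha$ indices, and $\lambda_a(\xi)=\alpha\cdot\xi$ for $a\in I_\alpha$. The other indices list the roots of $q(\cdot,\xi)$ in increasing order. A triple of indices is \emph{flat} if all three lie in the same $I_\alpha$. Define
\begin{equation}\label{Phi}
\Phi(\xi,\xi')=\prod_{(a_1,a_2,a_3)\text{ not flat}}\big(\lambda_{a_3}(\xi+\xi')-\lambda_{a_1}(\xi)-\lambda_{a_2}(\xi')\big).
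\end{equation}
An empty product equals $1$.

\begin{lemma}\label{lem:Phi}
$\Phi$ is a nonzero polynomial, and $\Phi(\xi,\xi')=\Phi(\xi',\xi)$.
\end{lemma}

\begin{proof}
The product is symmetric in the roots of $q(\cdot,\xi)$, in those of $q(\cdot,\xi')$, and in those of $q(\cdot,\xi+\xi')$. Since $q$ is monic in $\lambda$, the product is a polynomial in $(\xi,\xi')$. The symmetry in $\xi,\xi'$ is clear.

The functions $\lambda_a$ are continuous and positively homogeneous of degree one. They are analytic on the dense open set where $q(\cdot,\xi)$ has the largest number of distinct roots. Suppose that $\Phi\equiv0$. By Baire's theorem, one factor of \eqref{Phi} vanishes on a product of balls, and we may assume that its three terms are analytic there. Differentiating in $\xi$ and in $\xi'$ gives
\[
\nabla\lambda_{a_1}(\xi)=\nabla\lambda_{a_3}(\xi+\xi')=\nabla\lambda_{a_2}(\xi').
\]
As $\xi$ and $\xi'$ vary independently, all three gradients equal one constant vector $\alpha$. By Euler's identity, each of the three eigenvalues equals the linear function $\xi\mapsto\alpha\cdot\xi$ on an open set. No root of $q$ can do so, since otherwise $\lambda-\alpha\cdot\xi$ would divide $q$. So $a_1,a_2,a_3\in I_\alpha$, which is a contradiction.
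\end{proof}

\subsection{Convolution over a sublevel set}
The counting below is that of the Schwartz--Zippel lemma, applied to small values instead of zeros. The passage from a count to a convolution estimate follows \cite{BMN}.

\begin{lemma}\label{lem:thin}
Let $\Phi$ be any nonzero polynomial on $\R^d\times\R^d$. There is $c_\Phi>0$ such that, for all $N\ge1$ and all nonnegative $f,g,h\in\ell^2(\Gamma)$,
\begin{equation}\label{conv}
\sum_{|k|\le N,\ |\Phi(k,l)|<c_\Phi}f(k)g(l)h(k+l)\lesssim N^{\frac{d-1}2}\|f\|_{\ell^2}\|g\|_{\ell^2}\|h\|_{\ell^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_d$ and $x_{d+1},\dots,x_{2d}$ be the integer coordinates of $k$ and $l$ in a basis of $\Gamma$, and let $D=\deg\Phi$. Put $\Phi_0=\Phi$, and let $\Phi_j$ be the leading coefficient of $\Phi_{j-1}$ as a polynomial in $x_j$. Then $\Phi_j$ depends only on $x_{j+1},\dots,x_{2d}$, and $\Phi_{2d}$ is a nonzero constant. Set $\delta_j=2^{-D(2d-j)}|\Phi_{2d}|$ and $c_\Phi=\delta_0$. Every point with $|\Phi|<c_\Phi$ lies in one of the sets
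\[
\cT_j=\{|\Phi_{j-1}|<\delta_{j-1},\ |\Phi_j|\ge\delta_j\},\qquad1\le j\le2d.
\]
Fix $x_{j+1},\dots,x_{2d}$ with $|\Phi_j|\ge\delta_j$, and factor $\Phi_{j-1}=\Phi_j\prod_i(x_j-z_i)$ over $\mathbb C$. On $\cT_j$ we have $\prod_i|x_j-z_i|<2^{-D}$, so $|x_j-z_i|<\frac12$ for some $i$. Thus the integer $x_j$ takes at most $D$ values.

Suppose $j\le d$. For each $l$ there are then $O(N^{d-1})$ points $k$ with $|k|\le N$ and $(k,l)\in\cT_j$. Applying the Cauchy--Schwarz inequality in $k$ and then in $l$, we bound the sum over $\cT_j$ by
\[
CN^{\frac{d-1}2}\sum_lg(l)\Big(\sum_kf(k)^2h(k+l)^2\Big)^{1/2}\le CN^{\frac{d-1}2}\|f\|_{\ell^2}\|g\|_{\ell^2}\|h\|_{\ell^2}.
\]

Suppose $j>d$. Then membership in $\cT_j$ is a condition on $l$ alone, and each ball of radius $N$ contains $O(N^{d-1})$ such points $l$. So for each $m$ there are $O(N^{d-1})$ points $k$ with $|k|\le N$ and $(k,m-k)\in\cT_j$. The same argument applies, with $m=k+l$ as the outer variable and with $g$ and $h$ exchanged.
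\end{proof}

\subsection{Generic lattices}
Let $\Phi$ be given by \eqref{Phi}. We define $\mathfrak L$ as the set of lattices $\Gamma$ for which there are $c,C>0$ with
\begin{equation}\label{Dioph}
|\Phi(k,l)|\ge c(1+|k|+|l|)^{-C}\qquad\text{for all linearly independent }k,l\in\Gamma.
\end{equation}

\begin{lemma}
$g\Z^d\in\mathfrak L$ for almost every $g\in GL_d(\R)$.
\end{lemma}

\begin{proof}
We may assume that $d\ge2$ and $D=\deg\Phi\ge1$. Fix a ball $\mathfrak B$ of matrices with closure in $GL_d(\R)$. Let $k,l\in\Z^d$ be independent, and put $H=|k|+|l|$. The two singular values of the matrix with columns $k,l$ have product $|k\wedge l|\ge1$, so the smaller one is at least $1/H$. The image of $\mathfrak B$ under $g\mapsto(gk,gl)$ therefore contains a ball of radius $c/H$.

Some derivative of $\Phi$ of order $D$ is a nonzero constant. By the equivalence of norms on polynomials of degree at most $D$, we get $\sup|\Phi|\gtrsim\varrho^D$ on every ball of radius $\varrho$. Hence the polynomial $P(g)=\Phi(gk,gl)$ satisfies $\sup_{\mathfrak B}|P|\gtrsim H^{-D}$. The inequality of Brudnyi and Ganzburg \cite{BG} states that
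\[
\big|\{g\in\mathfrak B:|P(g)|\le t\sup\nolimits_{\mathfrak B}|P|\}\big|\le C(\mathfrak B,D)\,t^{1/D}
\]
for every nonzero polynomial $P$ of degree at most $D$. With $t=H^{-(2d+1)D}$ these measures are summable over $(k,l)$. The Borel--Cantelli lemma gives \eqref{Dioph} for almost every $g$, apart from finitely many pairs. Those pairs only affect $c$, since each $P$ is nonzero almost everywhere.
\end{proof}

\subsection{Proof of Proposition \ref{prop:res}}
Define a symmetric set $\cT\subset\Gamma^2$ as follows. In version (A), $\cT=\Gamma^2$. In version (B), $\cT=\{|\Phi|<c_\Phi\}$. In version (C), $\cT$ is the set of linearly dependent pairs. In each case
\begin{equation}\label{conv2}
\sum_{(k,l)\in\cT,\ |k|\le N,\ l\ne0}f(k)g(l)h(k+l)\lesssim N^{r/2}\|f\|_{\ell^2}\|g\|_{\ell^2}\|h\|_{\ell^2}.
\end{equation}
In version (B) this is Lemma \ref{lem:thin}. In the other two, each $l\ne0$ has $O(N^r)$ partners $k$, and we use the Cauchy--Schwarz inequality as above.

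Let $\mathcal R_\tau(Z)$ and $\mathcal N_\tau(Z)$ be the parts of $\cQ_\tau(Z,Z)-\cQ_\flat(Z)$ produced by the input frequencies $(k,l)\in\cT$ and $(k,l)\notin\cT$, respectively.

The symbols of $\cQ_\tau$ and $\cQ_\flat$ are $O(|k|+|l|)$, uniformly in $\tau$. By symmetry we may assume $|k|\le|l|$, and then $\langle k+l\rangle\lesssim\langle l\rangle$. By duality, $\|\mathcal R_\tau(Z)\|_{\sigma-1}$ is bounded by a constant times the supremum over $\|h\|_{\ell^2}=1$ of
\[
\sum_{(k,l)\in\cT}|\widehat Z_k|\ |l|\langle l\rangle^{\sigma-1}|\widehat Z_l|\ |h(k+l)|.
\]
Decompose the sum dyadically in $k$ and apply \eqref{conv2}. This gives the bound $C[Z]_r\|\nabla Z\|_{\sigma-1}$.

Now let $(k,l)\notin\cT$ with $|k|,|l|\le M$, and put $m=k+l$. Then $|\Phi(k,l)|\gtrsim M^{-C}$. Each factor in \eqref{Phi} is $O(M)$, so each has modulus at least $cM^{-C}$, with a larger $C$. Let $\mathsf Q(k,l)$ be the symbol of $\cQ$, and let $\Pi_\lambda(k)$ denote the eigenprojections of $A(k)$. The symbol of $\cQ_\tau$ is
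\[
\sum_{\lambda,\lambda',\lambda''}\varphi\big(\tau(\lambda''-\lambda-\lambda')\big)\,\Pi_{\lambda''}(m)\,\mathsf Q(k,l)\big[\Pi_\lambda(k)\,\cdot\,,\Pi_{\lambda'}(l)\,\cdot\,\big],\qquad\varphi(x)=\int_0^1e^{irx}dr.
\]
Suppose that $(\lambda,\lambda',\lambda'')$ can be labelled by a triple of indices that is not flat. Since $|\varphi(x)|\le2/|x|$, the corresponding term is $O(\tau^{-1}M^C)$.

The remaining terms have $(\lambda,\lambda',\lambda'')=(\alpha\cdot k,\alpha\cdot l,\alpha\cdot m)$ with $\alpha\in\cC$. For every $\alpha\in\cC$ these three eigenvalues have multiplicity exactly $m_\alpha$. Otherwise one of them would carry an index outside $I_\alpha$, and a factor of $\Phi(k,l)$ would vanish. So their eigenprojections are $P_\alpha(k)$, $P_\alpha(l)$, $P_\alpha(m)$, and $\varphi=1$. These terms add up to the symbol of $\cQ_\flat$.

Thus $\mathcal N_\tau$ has symbol $O(\tau^{-1}M^C)$, and its bound follows. For $\tau=\infty$ it vanishes, and we let $M\to\infty$ using \eqref{bil}. \qed

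\section{About the reduced and limit systems}\label{sec:limit}

\begin{proof}[Proof of Proposition \ref{prop:Z}]
Write $y_\sigma=\|\nabla Z\|_{\sigma-1}^2$ and $y=y_1$. Take $\gamma_2$ so large that $\tau\ge\tau_0$, $L^3/\tau\le\delta^2$ and $\|\mathcal N_\tau(Z)\|_{s-1}\le\delta$. This is possible because $L,1/\delta\le M$ and $M\ge2$.

Pair \eqref{Zeq} with $\ul Z$. The term with $\cA$ vanishes. By \eqref{cancel},
\[
\langle\cQ_\tau(Z,Z),\ul Z\rangle=\langle\cQ_\tau(Z,Z),Z\rangle-\ol{\cQ_\tau(Z,Z)}\cdot\ol Z=O(\delta^2).
\]
So \eqref{coer} gives $\frac d{dt}\|\ul Z\|^2+cy\lesssim\delta^2$, which proves \eqref{ZL2}. Using also $T\le1/\delta$ and Proposition \ref{prop:unif}(c),
\begin{equation}\label{basic}
\sup_{[0,T]}\|Z\|\lesssim R_0,\qquad\int_0^Ty\,dt\lesssim R_0^2.
\end{equation}
Next pair \eqref{Zeq} with $-\Delta(1-\Delta)^{\sigma-1}Z$, where $1\le\sigma\le s-1$. Proposition \ref{prop:res} and Young's inequality give
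\begin{equation}\label{ysig}
y_\sigma'+c\|\nabla^2Z\|_{\sigma-1}^2\lesssim[Z]_r^2\,y_\sigma+\|\cQ_\flat(Z)\|_{\sigma-1}^2+\delta^2,\qquad y_\sigma(0)\lesssim R^2.
\end{equation}
In all cases of Theorem \ref{thmC} the term $\cQ_\flat$ is absent: either we use version (A), or all flat velocities are inert. The three alternatives in case (i) give $r=1$, by versions (A), (B) and (C). The two alternatives in case (ii) give $r=2$, by versions (A) and (B).

\emph{Case (ii).} Here $s_0=1$. By \eqref{interp} and \eqref{basic}, for every $c'>0$,
\begin{equation}\label{crit}
[Z]_2^2\,y\lesssim\big(R_0^2+R_0\|\nabla^2Z\|\big)y\le c'\|\nabla^2Z\|^2+C(c')R_0^2\,y(1+y).
\end{equation}
So $(1+y)'\lesssim R_0^2\,y(1+y)+\delta^2$. Gronwall's inequality and \eqref{basic} give $y\lesssim R^2e^{CR_0^4}$.

\emph{Case (i).} Let $\mathsf Y=R^2+\sup_{[0,T]}y$. By \eqref{interp}, $[Z]_1^2\lesssim R\mathsf Y^{1/2}$. Integrating \eqref{ysig} with $\sigma=1$ and using \eqref{basic}, we get $\mathsf Y\lesssim R^2+R^3\mathsf Y^{1/2}$. Thus $\mathsf Y\lesssim R^6$ and $[Z]_1^2\lesssim R^4$. Now take $\sigma=s_0$ in \eqref{ysig}. The dissipation absorbs the part of $CR^4y_{s_0}$ with frequencies $|k|^2\ge C'R^4$, if $C'$ is large. What is left is
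\[
y_{s_0}'\lesssim R^{4s_0}y+\delta^2.
\]
By \eqref{basic}, $y_{s_0}\lesssim R^{4s_0+2}$. Since $R\ge2$, this gives $\|Z\|_{s_0}\le R^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Use version (A) of Proposition \ref{prop:res} if $d\le2$, version (B) if $d=3$, and version (C) otherwise. In each case $r\le2$. Put $h=0$ if $d\le2$. Otherwise let $h(t)$ be the sum of $\|\cP_\alpha\cV\|_{L^\infty}^2$ over the flat velocities that are not inert. Then $h\in L^1(0,T^*)$.

Let $y_\sigma=\|\nabla\cV\|_{\sigma-1}^2$ and $y=y_1$. By \eqref{LSenergy}, the bounds \eqref{basic} hold for $\cV$ on $[0,T^*)$. The derivation of \eqref{ysig}, together with \eqref{tame}, gives
\begin{equation}\label{ylim}
y_\sigma'+c\|\nabla^2\cV\|_{\sigma-1}^2\lesssim\big([\cV]_2^2+h\big)y_\sigma\qquad(\sigma=1,\ s).
\end{equation}
For $\sigma=1$, inequality \eqref{crit} yields $y'+c\|\nabla^2\cV\|^2\lesssim(R_0^2y+h)(1+y)$. So $y$ is bounded, and $\|\nabla^2\cV\|^2$ is integrable on $(0,T^*)$.

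For $\sigma=s$ we use $[\cV]_2^2\lesssim R_0^2+\|\nabla^2\cV\|^2$. The high frequencies of $R_0^2y_s$ are absorbed as before, and we obtain
\[
y_s'\lesssim\big(\|\nabla^2\cV\|^2+h\big)y_s+R_0^{2s}y.
\]
By Gronwall's inequality, $\|\cV\|_s$ is bounded on $[0,T^*)$. Hence $T^*=\infty$.
\end{proof}

\section{Application to compressible fluids}\label{sec:fluids}

\subsection{Verification of the hypotheses}
In \eqref{MHD} take $W_1=\rho-\rho^\circ$, and let the constraint be $\dv\bB=0$. Replace the induction equation by
\[
\partial_t\bB+\tfrac1\eps(v\cdot\nabla\bB-\bB\cdot\nabla v+\bB\dv v)=\eta\Delta\bB-\nabla\eta\times\curl\bB.
\]
The two forms agree when $\dv\bB=0$. The new one implies
\[
\partial_t\dv\bB+\tfrac1\eps\dv(v\dv\bB)=\dv(\eta\nabla\dv\bB),
\]
so the constraint is propagated. Multiply the mass equation by $p_\rho/\rho$ and the temperature equation by $1/\theta$. This gives (H1), with
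\[
A^0=\diag(p_\rho/\rho,\ \rho I,\ \rho e_\theta/\theta,\ I).
\]
Let $S$ be the specific entropy, $\theta\,dS=de+p\,d(1/\rho)$. The conserved densities $U$ are mass, momentum, total energy and $\bB$. Then (H2) holds with
\[
E=\rho(e-\theta^\circ S)+\tfrac12\rho|v|^2+\tfrac12|\bB-\bB^\circ|^2-(\text{an affine function of }\rho).
\]
Finally, $A(\xi)$ maps a pure density perturbation to a vector with nonzero velocity component. This proves (H3). For the NSF system we simply omit $\bB$.

Write $V=(\tilde\rho,u,\tilde\theta,\bb)$. The linearized pressure and entropy
\[
\pi=p_\rho^\circ\tilde\rho+p_\theta^\circ\tilde\theta,\qquad\varsigma=S_\rho^\circ\tilde\rho+S_\theta^\circ\tilde\theta
\]
can be used as coordinates in place of $(\tilde\rho,\tilde\theta)$, and they are orthogonal for the entropy scalar product. Let $c_s>0$ be the sound speed. When $\bB$ is absent,
\begin{equation}\label{Qu}
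\cQ(V,V)_u=u\cdot\nabla u-(\rho^\circ)^{-2}\tilde\rho\,\nabla\pi+\text{a gradient}.
\end{equation}
Let $S_2$ be the quadratic Taylor term of $S$. The inviscid flow transports $S$, and the quadratic part of this identity is
\begin{equation}\label{Qs}
\cQ(V,V)_\varsigma=u\cdot\nabla\varsigma-S_2'(V)\cA V.
\end{equation}

\subsection{Proof of Corollary \ref{corNSF}}
Here $\det(\lambda-A(\xi))=\lambda^d(\lambda^2-c_s^2|\xi|^2)$, so $\cC=\{0\}$. Let $\mathbb P$ be the Leray projection. The field $\cP_0V$ has $\pi=0$, velocity $w=\mathbb P\ul u$ and entropy $\vartheta=\ul\varsigma$. In the coordinates $(w,\vartheta)$, formulas \eqref{Qu} and \eqref{Qs} give
\[
\cQ_\flat(V)=\big(\mathbb P(w\cdot\nabla w),\ w\cdot\nabla\vartheta\big).
\]

(a) The convergence follows from Theorems \ref{thmA} and \ref{thmB}. For the threshold it suffices to prove $\|Z\|_1\le R^C$ in Proposition \ref{prop:Z}, since the proof of Theorem \ref{thmC} then applies unchanged. We use version (B) of Proposition \ref{prop:res}, with $r=1$. Let $w,\vartheta$ be the flat components of $Z$, and let $\mathsf Y=R^2+\sup y$. As before, $[Z]_1^2\lesssim R\mathsf Y^{1/2}$.

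The projection $Z\mapsto w$ annihilates $\cA Z$ and maps $\cD_\tau Z$ to $(\mu^\circ/\rho^\circ)\Delta w$. In two dimensions $\langle w\cdot\nabla w,\Delta w\rangle=0$. So \eqref{Zeq} gives
\[
\frac d{dt}\|\nabla w\|^2\lesssim[Z]_1^2\,y+\delta^2.
\]
By \eqref{basic}, $\|\nabla w\|^2\lesssim R^3\mathsf Y^{1/2}$. An integration by parts and Ladyzhenskaya's inequality give
\[
|\langle\cQ_\flat(Z),\Delta Z\rangle|\lesssim\|\nabla w\|\,\|\nabla\vartheta\|_{L^4}^2\lesssim\|\nabla w\|\,y^{1/2}\|\nabla^2Z\|.
\]
Hence $y'\lesssim(\|\nabla w\|^2+[Z]_1^2)y+\delta^2$. Using \eqref{basic} again, $\mathsf Y\lesssim R^2+R^5\mathsf Y^{1/2}$. Therefore $\mathsf Y\lesssim R^{10}$.

(b) The flat components of $\cV$ satisfy the closed system \cite{JL,CGHJ}
\begin{equation}\label{INSF}
\partial_tw+\mathbb P\big((\bar u+w)\cdot\nabla w\big)=\frac{\mu^\circ}{\rho^\circ}\Delta w,\qquad\partial_t\vartheta+(\bar u+w)\cdot\nabla\vartheta=\kappa'\Delta\vartheta,
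\end{equation}
with $\bar u$ constant and $\kappa'>0$. We recall the reason. The field $\cP_0\cQ_\infty(V,V)$ is the average in $r$ of $\cP_0\cQ(V_r,V_r)$, where $V_r=e^{-r\cA}V$. Split $V_r$ into its part in $\ker\cA$ and its acoustic part. The first gives the transport terms in \eqref{INSF}, and the cross terms average to zero. For the acoustic part, $\varsigma=0$, $u$ is a gradient, and $\tilde\rho$ is a multiple of $\pi$. So \eqref{Qu} is a gradient, while \eqref{Qs} equals $\partial_rS_2(V_r)$ and averages to zero. The diffusion terms come from $\cP_0\cD_\infty=\cP_0\cD\cP_0$.

By uniqueness, $\bar u+w=u^I$ as long as both exist. The maximum principle bounds $\vartheta$. If $u^I\in C([0,T];H^s)$ and $T^*\le T$, then the integral in Theorem \ref{thmB} is finite, which is a contradiction. So $T^*>T$.

If $u^I$ is global, it follows that $T^*=\infty$. A global strong solution of the Navier-Stokes equations on $\T$ converges to its mean exponentially in $H^s$. The same then holds for $\vartheta$, which solves a linear equation. So the integral in Theorem \ref{thmB} is finite, and $\cV$ is bounded in $H^s$. In both cases Theorem \ref{thmA} applies. \qed

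\subsection{Proof of Corollary \ref{corMHD}}
By Theorems \ref{thmA}--\ref{thmC}, it suffices to show that all flat velocities are inert. Let $\alpha_A=\bB^\circ/\sqrt{\rho^\circ}\neq0$. The characteristic polynomial is $\lambda^2(\lambda^2-(\alpha_A\cdot\xi)^2)\,q(\lambda,\xi)$, where
\[
q(\lambda,\xi)=\lambda^4-(c_s^2+|\alpha_A|^2)|\xi|^2\lambda^2+c_s^2|\xi|^2(\alpha_A\cdot\xi)^2
\]
describes the magnetosonic waves. If $q(\alpha\cdot\xi,\xi)\equiv0$, then $|\xi|^2$ divides $(\alpha\cdot\xi)^4$. This forces $\alpha=0$ and then $\alpha_A=0$, which is excluded. So $\cC=\{0,\pm\alpha_A\}$, with $m_0=2$ and $m_{\pm\alpha_A}=1$.

Let $\alpha=0$. When $P_0(k)\ne0$, its range is spanned by a pure entropy perturbation and by a pure magnetic perturbation parallel to $k$. In particular its elements have $u=0$. For admissible $V$, the field $V'=\cP_0V$ has $u=\bb=0$. Then $\cQ(V',V')$ has only a velocity component, and $\cP_0$ annihilates it.

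Let $\alpha=\pm\alpha_A$. Every vector with
\begin{equation}\label{alf}
\tilde\rho=\tilde\theta=0,\qquad u\cdot k=u\cdot\bB^\circ=0,\qquad\bb=\mp\sqrt{\rho^\circ}\,u
\end{equation}
is an eigenvector of $A(k)$ for $\alpha\cdot k$, and nonzero vectors of this form exist for every $k$. So the range of $P_\alpha(k)$ consists of such vectors. For $V'=\cP_\alpha V$, the density and temperature components of $\cQ(V',V')$ vanish. The other two are
\[
\cQ(V',V')_u=u\cdot\nabla u-\frac{\bb\cdot\nabla\bb}{\rho^\circ}+\frac{\nabla|\bb|^2}{2\rho^\circ}=\tfrac12\nabla|u|^2,\qquad\cQ(V',V')_\bb=u\cdot\nabla\bb-\bb\cdot\nabla u=0.
\]
A gradient velocity is orthogonal to all modes \eqref{alf}. So $\alpha$ is inert. \qed

\begin{remark}
Theorem \ref{thmC} also covers nonlinear viscoelasticity in dimension $d\ge2$,
\[
\partial_t\mathsf F=\eps^{-1}\nabla v,\qquad\partial_tv=\eps^{-1}\dv\Sigma'(\mathsf F)+\Delta v,\qquad\curl\mathsf F=0,
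\]
near a state where $\Sigma''$ is positive definite. Here $A^0=\diag(\Sigma'',I)$, and $E$ is the relative energy. The acoustic tensor is positive definite, which gives (H3). It also shows that $0$ is the only flat velocity and that $\cP_0V=0$ for admissible $V$. So \eqref{inert} holds trivially.
\end{remark}

\end{document}
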